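# Deep Cuts for Generalized Sorting: Nearly Linear Query Complexity in Every Graph

Claude

*Autonomous unpublished manuscript*

## Abstract

In generalized sorting, $n$ items have a hidden order, only the edges of a given graph may be compared, and consecutive items are promised to be adjacent. We give a randomized polynomial-time algorithm that always finds the order and makes $O(n\log^4 n)$ comparisons with high probability. This is optimal up to logarithmic factors. It improves the bounds $\widetilde O(n^{3/2})$ of Huang, Kannan and Khanna and $\widetilde O(\sqrt{mn})$ of Kuszmaul and Narayanan, where $m$ is the number of edges.

The main step shows that any acyclic orientation of any graph can be learned up to $O(n\log n)$ errors with $O(n\log^4n)$ queries. We reduce this task to chasing nested faces of a cube. Each sampled error is either explained by the trajectory of a selector or produces a deep cut. The selector moves little, so its trajectory has a short description and also locates errors that were never sampled. More generally, orientations of width $\kappa$ can be learned exactly with $\widetilde O(n\kappa)$ queries, which is also nearly optimal.

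## 1 Introduction

Sorting takes $\Theta(n\log n)$ comparisons when every pair of items may be compared. The same bound holds for matching nuts and bolts, where the allowed pairs form a complete bipartite graph [ABF+94, KMS98]. In *generalized sorting*, the allowed pairs form an arbitrary known graph with $m$ edges. The only promise is that the order is recoverable, that is, consecutive items are adjacent.

Huang, Kannan and Khanna [HKK11] gave a randomized algorithm with $\widetilde O(n^{3/2})$ comparisons, and Kuszmaul and Narayanan [KN21] improved this to $\widetilde O(\sqrt{mn})$. To our knowledge these are the best bounds for general graphs, while the best lower bound is $\Omega(n\log n)$. Whether a nearly linear number of comparisons suffices in every graph has been open since [HKK11].

The square root has a simple source. Given a guess of all edge directions with $w$ errors, one can finish sorting with $O(n\log n+w)$ queries [LRSZ21]. Finding one error by sampling costs $m/w$ queries. Since there are $n!$ orders, the usual learning argument asks for $\widetilde O(n)$ sampled errors before it improves the guess. Balancing $w$ against $nm/w$ gives $\sqrt{mn}$.

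We prove that $O(n\log^4 n)$ comparisons suffice. The reason is that $\widetilde O(n^2/m)$ sampled errors are already enough to confine half of all errors to a small set of edges. Sampling them costs $\widetilde O(n^2/w)$ queries, which is nearly linear whenever $w\ge n$.

Our argument resembles one that Martínez-Rubio and Guzmán [MG26] used for nonsmooth convex optimization. They keep a point in a shrinking convex set. Each query either achieves its goal or cuts the set far from that point, and a bound on the point's total movement limits the number of cuts.

Here the convex sets are faces of $[0,1]^n$, and the point is the indicator of a set of marked vertices. We scan the sampled errors $u\to v$ from large $u$ to small $u$, and we consider marking the larger neighbors of $u$. Acyclicity guarantees that $v$ is still unmarked. There are then two cases.

- If $u$ has few unmarked neighbors, the marking times identify $v$ as one of a few suspects.
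- Otherwise, marking those neighbors is a deep cut, which moves the point far in $\ell_1$.

The total movement is at most $n$, so deep cuts are rare. The marking times depend only on the deep cuts. There are therefore few possible sets of suspects, and one that explains the sample must explain many other errors.

**Contributions.** The result has three parts.

1. We reduce the localization of errors to chasing nested faces of the cube (Proposition 3.3).
2. We use this reduction to orient any graph with at most $O(n\log n)$ errors. No promise on the hidden order is needed (Theorem 2.1).
3. We extend the completion procedure of [LRSZ21] to orientations of any width (Proposition 6.1).

Together they give Theorem 2.2, which Proposition 7.1 matches up to logarithmic factors.

### 1.1 Further related work

**Restricted comparisons.** For random graphs with a planted Hamiltonian path, [KN21] obtains $O(n\log(np))$ comparisons, where $p$ is the edge probability. Banerjee and Richards [BR16] give bounds in terms of the number of forbidden pairs. Posets of bounded width are sorted in [DKM+11] when all pairs are allowed, and in [JWZZ24] for random and complete bipartite query graphs. Those two works also allow the answer "incomparable", which we do not treat.

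**Chasing convex sets.** Selectors for nested convex bodies are studied in [BKL+20] and applied to optimization in [MG26, LGD+26]. We share with [MG26] the comparison of cut depth with total movement, and take from it the terms *serious* and *null* step. Our selector is the minimum-norm point, which is their potential-energy selector. We do not need their Gaussian selector. Their bound for $T$ arbitrary requests in the cube is $\widetilde O(n\sqrt T)$ in $\ell_1$. Our requests are faces, for which the bound $n$ is elementary.

**Containers and sampling.** Describing a set by a few vertices, each of which removes many candidates, is the container method of Kleitman and Winston [KW82]; see also [BMS15, ST15]. Our sweep can be read as an ordered version of that method. Passing from short descriptions to unseen examples is Occam's razor [BEHW87]. Repeatedly sampling violated constraints goes back to Clarkson [Cla95].

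## 2 Setting and main results

Let $G=(V,E)$ be a known simple graph with $n\ge2$ vertices and $m$ edges, and set
$$L=\lceil\log_2(2+m/n)\rceil=O(\log n).$$
A hidden total order $\prec$ on $V$ is fixed before the algorithm starts. A *query* names an edge and returns its smaller endpoint. Answers are stored, so no edge is paid for twice.

An arc $u\to v$ is *right* if $u\prec v$ and *wrong* otherwise. An *orientation* chooses one arc for each edge and may contain cycles. The *true orientation* consists of the right arcs. Its *width* is the largest number of vertices no two of which are joined by a directed path. The promise of generalized sorting says exactly that the width is $1$. In that case the true orientation determines $\prec$.

**Theorem 2.1 (Nearly correct orientation).** There is a randomized polynomial-time algorithm with the following guarantee for every $G$ and $\prec$. With probability $1-O(n^{-3})$, it makes $O(nL^3\log n)$ queries and returns an orientation with at most $nL$ wrong arcs.

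**Theorem 2.2 (Generalized sorting).** There is a randomized polynomial-time algorithm that always returns the true orientation. If the width is $\kappa$, which the algorithm need not know, it makes
$$O\big(nL^3\log n+n\kappa\log^2 n\big)$$
queries, with probability $1-O(n^{-3})$ and in expectation. In particular, generalized sorting takes $O(n\log^4n)$ comparisons in every graph.

All proofs are in the appendices. They use two standard Chernoff bounds for a binomial variable $X$:
$$\mathbb E X\ge\mu\ \Rightarrow\ \mathbb P(X\le\mu/2)\le e^{-\mu/8},\qquad
\mathbb E X\le\mu\ \Rightarrow\ \mathbb P(X\ge2\mu)\le e^{-\mu/3}.\tag{1}$$

## 3 The modular sweep algorithm

A *bundle* $b$ is a set of arcs with a common tail $t(b)$. Write $N(b)$ for its set of heads, and
$$N^+(b)=\{v\in N(b):t(b)\prec v\}$$
for the heads of its right arcs. Fix positive integers $\Delta$ and $\theta$. A family of at most $2n$ disjoint bundles is *light* if each bundle has at most $\Delta$ arcs and at most $\theta$ wrong arcs. In this section we fix a light family and let $W$ be its set of wrong arcs.

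A list of bundles $\Lambda=(b_1,\dots,b_j)$ defines marked sets and nested faces
$$Z_i=N^+(b_1)\cup\dots\cup N^+(b_i),\qquad
K_i=\{z\in[0,1]^V: z_v=1\text{ for all }v\in Z_i\},$$
with $Z_0=\varnothing$. The selector is the minimum-norm point $z^i=\mathbf 1_{Z_i}$ of $K_i$. The *arrival time* of a vertex $v$ is
$$\lambda(v)=\min\{i:v\in Z_i\},$$
with $\lambda(v)=\infty$ if $v$ is never marked.

The *suspect set* $F(\Lambda)$ contains, from every bundle $b$ of the family, the $\min\{2\theta,|b|\}$ arcs whose heads arrive latest. Ties are broken by a fixed numbering of $V$. Thus
$$|F(\Lambda)|\le4n\theta.\tag{2}$$
Computing $F(\Lambda)$ requires querying only the bundles in $\Lambda$.

> **Algorithm 1 (Sweep).** *Input:* samples $a_1,\dots,a_s\in W$, possibly with repetitions.
>
> 1. Query every arc of every bundle that contains a sample.
> 2. Choose a linear order on $V$ consistent with these answers. Sort the samples so that their tails are nonincreasing in that order.
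> 3. Start with $\Lambda$ empty and $Z=\varnothing$. For each sample in turn, let $b$ be its bundle.
>    - If $|N^+(b)\setminus Z|\ge\theta$, append $b$ to $\Lambda$ and set $Z\leftarrow Z\cup N^+(b)$. This is a *null step*.
>    - Otherwise do nothing. This is a *serious step*.
> 4. Return $F(\Lambda)$.

**Lemma 3.1 (Null steps are deep cuts).** Each null step moves the selector by at least $\theta$ in $\ell_1$. There are at most $n/\theta$ null steps.

**Lemma 3.2 (Serious steps are explained).** A sample processed in a serious step belongs to the returned set $F(\Lambda)$.

So the output contains all but $n/\theta$ of the samples, and it is described by at most $n/\theta$ bundles. This is enough for it to generalize.

**Proposition 3.3 (From movement to covering).** Suppose $W\neq\varnothing$, and let
$$k=\lfloor n/\theta\rfloor,\qquad s=\lceil16(k+5)\ln(2n+1)\rceil.\tag{3}$$
Run Algorithm 1 on $s$ independent uniform samples from $W$. It makes at most $s\Delta$ queries. With probability at least $1-n^{-5}$, its output contains at least half of $W$.

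## 4 Warm-up: a hidden rectangle

The following example shows what the sweep learns. Let $G$ be bipartite with sides $X$ and $Y$, and guess that every edge points from $X$ to $Y$. Suppose that, for hidden sets $X'\subseteq X$ and $Y'\subseteq Y$, the order is
$$X\setminus X'\ \prec\ Y'\ \prec\ X'\ \prec\ Y\setminus Y'.$$
The wrong arcs are those between $X'$ and $Y'$.

Every sample has its tail in $X'$. A null step therefore marks at least $\theta$ new vertices of $Y\setminus Y'$ and none of $Y'$. After at most $n/\theta$ null steps, a typical sampled tail has few unmarked neighbors, and its wrong arcs all lead to them. One sampled error thus gives information about a whole neighborhood.

A general order has many such thresholds. Scanning the samples from the top lets a single trajectory serve all of them.

## 5 Nearly correct orientations in every graph

One *pass* orients at least half of a given edge set with at most $n$ errors. It first builds a light family and then repeatedly sets the suspects aside.

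Let $E'\subseteq E$ have $m'>32nL$ edges. Put
$$\Delta=\lceil m'/n\rceil,\qquad \theta=\Big\lfloor\frac{m'}{16nL}\Big\rfloor,$$
and define $s$ by (3). Then
$$2\le\theta\le n,\qquad \theta\ge\frac{m'}{32nL},\qquad \Delta\le\frac{2m'}n,\qquad \frac\Delta\theta\le64L.\tag{4}$$

> **Algorithm 2 (One pass).**
>
> 1. Query $\lceil2^{10}L(n+5)\ln n\rceil$ independent uniform edges of $E'$. Orient $E'$ by any linear order consistent with the answers.
> 2. Split the arcs leaving each vertex into bundles of size $\Delta$ and at most one smaller bundle. For each bundle perform $r=\lceil60(\Delta/\theta)\ln n\rceil$ trials. A trial draws a uniform index in $\{1,\dots,\Delta\}$ and queries the arc with that index, if there is one. Discard the bundle if more than $r\theta/(2\Delta)$ trials find a wrong arc.
> 3. Repeat at most $L$ times, stopping if no arcs remain:
>    - Query $\lceil2sm'/n\rceil$ independent uniform arcs among those remaining.
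>    - If fewer than $s$ draws are wrong, go to step 4.
>    - Otherwise run Algorithm 1 on the first $s$ wrong draws, and discard the arcs that it returns.
> 4. Return the remaining arcs.

**Proposition 5.1 (One pass).** Algorithm 2 makes $O(nL^2\log n)$ queries. With probability at least $1-(1+2n+2L)n^{-5}$, it returns at least $m'/2$ arcs, of which at most $n$ are wrong.

The discarded edges form the input of the next pass. After at most $L$ passes, few enough edges remain to query them all.

## 6 Exact completion

We now correct an orientation $D$ of $G$ with $w$ wrong arcs. For width $1$, Lu, Ren, Sun and Zhang [LRSZ21] do this with $O(n\log n+w)$ queries. We follow their scheme of growing a set of finished vertices. We use random batches so that the procedure applies to every width.

For each vertex $u$, let $P_u$ be its set of in-neighbors in $D$, and let $S_u=\{v\in P_u:v\prec u\}$. For $A\subseteq V$ and $v,v'\in A$, write $v\le_Av'$ if the true orientation of $G[A]$ has a directed path from $v$ to $v'$, possibly of length zero.

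> **Algorithm 3 (Completion with parameter $\kappa$).** Set $h=\lceil(\kappa+7)\log_2(n+1)\rceil$ and $A=\varnothing$. For each $u$, set $U_u=P_u$ and $C_u=\varnothing$.
>
> Call $u\notin A$ *ready* if $C_u\subseteq A$ and $C_u$ has at most $\kappa$ maximal elements under $\le_A$. While $A\ne V$:
>
> 1. If no vertex is ready, report failure and stop. Otherwise *activate* the ready vertex $u$ of smallest index.
> 2. Delete from $U_u$ every $v$ such that $v\le_Ac$ for some $c\in C_u$.
> 3. If $U_u=\varnothing$, add $u$ to $A$. Otherwise draw a new batch as follows.
>    - Repeatedly draw $v\in U_u$ uniformly and query the edge $uv$. Delete $v$ from $U_u$ if $v\to u$ is wrong.
>    - Stop after $h$ right draws, counted with repetition, or when $U_u$ is empty.
>    - Replace $C_u$ by the set of right draws.

**Proposition 6.1 (Completion).** Algorithm 3 runs in polynomial time for $\kappa\le 2n$. It either determines the true orientation or reports failure, and it never reports failure when the width is at most $\kappa$. Whatever the width, with probability $1-O(n^{-4})$ it queries only $O(n\kappa\log^2n)$ right arcs of $D$.

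## 7 Near optimality in the comparison model

Standard arguments show that Theorem 2.2 can be improved by at most logarithmic factors.

**Proposition 7.1 (Lower bounds).** Consider randomized algorithms that always return the true orientation.

(a) If $r\ge2$ divides $n$, there is a graph with at most $3nr/2$ edges on which instances of width $1$ require $\Omega(n\log r)$ queries in expectation.

(b) If $\kappa\ge2$ and $2\kappa$ divides $n$, there is a graph on which instances of width at most $\kappa$ require $\Omega(n\kappa)$ queries in expectation.

## 8 Discussion

Forbidding comparisons increases the randomized query complexity of sorting by at most a polylogarithmic factor, provided the order stays recoverable. The proof uses a movement bound to limit how many samples influence a hypothesis, whereas in optimization such a bound limits iterations.

Two questions remain. We do not know whether $O(n\log n)$ comparisons suffice. Our three extra factors of $L$ come from the number of passes, the number of sweeps per pass, and the size of each suspect set. We also rely on sampling to find errors, so the argument gives no deterministic bound.

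## Appendix A. Proofs from Section 3

**Proof of Lemma 3.1.** Appending $b$ intersects the current face with the halfspace
$$\sum_{v\in N^+(b)}z_v\ge|N^+(b)|.$$
The selector moves by exactly $|N^+(b)\setminus Z|\ge\theta$ in $\ell_1$. Its coordinates are nondecreasing and lie in $[0,1]$. Hence, if there are $j$ null steps,
$$j\theta\le\sum_{i=1}^j\|z^i-z^{i-1}\|_1=|Z_j|\le n.\qquad\square$$

**Proof of Lemma 3.2.** Let the sample be $u\to v$, in bundle $b$. Since it is wrong, $v\prec u$. Suppose it is processed when the list has length $i$, so that the marked set is $Z_i$.

We first show that $v\notin Z_i$. Otherwise $v\in N^+(b')$ for the bundle $b'$ of an earlier sample. Step 1 queried both $b$ and $b'$, so its answers include $t(b')\prec v$ and $v\prec u$. The order chosen in step 2 therefore puts $t(b')$ strictly below $u$. This contradicts the fact that tails are processed in nonincreasing order.

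Now let $Y=N(b)\setminus Z_i$, so that $v\in Y$. The step is serious, so $Y$ contains fewer than $\theta$ heads of right arcs of $b$. The family is light, so $Y$ contains at most $\theta$ heads of wrong arcs of $b$. Thus $|Y|<2\theta$.

With respect to the final list, every vertex of $Y$ has arrival time greater than $i$, and every vertex of $N(b)\setminus Y$ has arrival time at most $i$. So $Y$ consists of the $|Y|$ latest heads of $b$. All arcs of $b$ with heads in $Y$ belong to $F(\Lambda)$, including the sample. $\square$

**Proof of Proposition 3.3.** At most $s$ bundles are queried, each with at most $\Delta$ arcs.

There are at most $(2n+1)^k$ lists of at most $k$ bundles. The family and the hidden order are fixed before sampling, so each list $\Lambda$ determines a set $F(\Lambda)$ that does not depend on the samples. Call a list *bad* if $|W\setminus F(\Lambda)|>|W|/2$.

For a fixed bad list, the number of samples outside $F(\Lambda)$ is binomial with mean greater than $s/2$. Since $k\le s/4$, (1) shows that this number is at most $k$ with probability at most $e^{-s/16}$. By a union bound, with probability at least
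$$1-(2n+1)^ke^{-s/16}\ge1-n^{-5},$$
every bad list misses more than $k$ samples.

By Lemmas 3.1 and 3.2, the list produced by Algorithm 1 has length at most $k$ and misses at most $k$ samples. On the event above it is therefore not bad. $\square$

## Appendix B. Proofs from Section 5

**Proof of Proposition 5.1.** Each probability below is conditional on the past and on the success of all earlier steps.

*The initial orientation.* Put $\varepsilon=2^{-10}/L$. A fixed linear order that is wrong on more than $\varepsilon m'$ edges of $E'$ agrees with all answers of step 1 with probability at most $n^{-(n+5)}$. There are at most $n^n$ orders. So, except with probability $n^{-5}$, the orientation has at most $\varepsilon m'$ wrong arcs.

*A light family.* Step 2 creates at most $n+m'/\Delta\le2n$ bundles. Let $\mu=r\theta/\Delta\ge60\ln n$. For a bundle with $\omega$ wrong arcs, the number of trials that find one is binomial with mean $\mu\omega/\theta$. The bundle is discarded when this number exceeds $\mu/2$. By (1):

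- if $\omega>\theta$, the bundle is kept with probability at most $e^{-\mu/8}\le n^{-5}$;
- if $\omega<\theta/4$, the bundle is discarded with probability at most $e^{-\mu/12}\le n^{-5}$.

Except with probability $2n\cdot n^{-5}$, the kept bundles form a light family and every discarded bundle has at least $\theta/4$ wrong arcs. By (4), the number of arcs discarded in step 2 is then at most
$$\frac{4\varepsilon m'}{\theta}\,\Delta\le256\,\varepsilon Lm'=\frac{m'}4.$$

*The sweeps.* Deleting arcs keeps the family light. Consider one repetition of step 3, and let $W$ be the set of remaining wrong arcs.

If $|W|>n$, each draw is wrong with probability at least $n/m'$, so the expected number of wrong draws is at least $2s$. By (1), the repetition finds fewer than $s$ of them with probability at most $e^{-s/4}\le n^{-5}$.

Conditionally on which draws are wrong, the wrong draws are independent and uniform on $W$. If a sweep is run, Proposition 3.3 therefore shows that it removes at least half of $W$, except with probability $n^{-5}$.

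Hence, except with probability $2Ln^{-5}$, step 3 either stops early with $|W|\le n$ or halves $|W|$ a total of $L$ times. In the second case $|W|\le m'/2^L\le n$ at the end.

By (2), step 3 discards at most $4n\theta L\le m'/4$ arcs. So at least $m'/2$ arcs are returned. Adding the failure probabilities gives $(1+2n+2L)n^{-5}$.

*The number of queries.* Step 1 makes $O(nL\log n)$ queries. Step 2 makes at most $2nr=O(nL\log n)$. Since $\theta\le n$, we have $s=O((n/\theta)\log n)$. By (4), one repetition of step 3 makes at most
$$\Big\lceil\frac{2sm'}n\Big\rceil+s\Delta=O\Big(\frac{m'}\theta\log n\Big)=O(nL\log n)$$
queries. There are at most $L$ repetitions. $\square$

## Appendix C. Proofs from Sections 6 and 7

**Proof of Proposition 6.1.**

*Correctness.* Always $C_u\subseteq S_u$. A vertex $v$ leaves $U_u$ only if a query shows that $v\to u$ is wrong, or if $v\le_Ac\prec u$ for some $c\in C_u$. In both cases the direction of $uv$ is known.

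By induction, every arc of $D$ that enters a vertex of $A$ has a known true direction. In particular the algorithm knows $\le_A$. When $A=V$, it knows the true orientation.

*Running time.* Each activation of $u$ after the first either adds $u$ to $A$ or shrinks $U_u$, because step 2 deletes $C_u$. A batch takes at most $h+n$ draws. So the running time is polynomial.

*Progress.* Suppose the width is at most $\kappa$, and let $u$ be the $\prec$-least vertex outside $A$. Every vertex of $C_u$ precedes $u$, so $C_u\subseteq A$. A directed path between two vertices of $C_u$ visits only vertices that precede $u$, so it lies in $A$. Hence no two maximal elements of $C_u$ under $\le_A$ are joined by a directed path in $G$. There are at most $\kappa$ of them, so $u$ is ready.

*The number of queries.* Give each vertex its own random tape. Fix $u$, and condition on the tapes of all other vertices. Consider the auxiliary run in which $u$ is never activated and which continues until no other vertex is ready. Let $\mathcal A$ be the collection of values that $A$ takes in this run. It has at most $n$ members and does not depend on the tape of $u$.

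Until $u$ enters $A$, activating $u$ changes neither $A$ nor the state of any other vertex. So the other vertices are activated in the same order as in the auxiliary run. Consequently $A\in\mathcal A$ at every activation of $u$.

Condition also on the past when $u$ starts a batch, and suppose that $X=U_u\cap S_u$ is nonempty. No element of $X$ is deleted during the drawing, so the $h$ right draws are independent and uniform on $X$. For $A'\in\mathcal A$ and $M\subseteq A'$ with $|M|\le\kappa$, define
$$Y(A',M)=\{v\in X\cap A':v\le_{A'}c\text{ for some }c\in M\}.$$
There are at most $n(n+1)^\kappa$ such sets, and all are fixed before the batch is drawn. The probability that one of them has size at most $|X|/2$ and contains the whole batch is at most
$$n(n+1)^\kappa2^{-h}\le n^{-6}.$$

Suppose this does not happen. At the next activation of $u$, if there is one, the batch is contained in $Y(A,M)$, where $M$ is its set of maximal elements. Step 2 deletes $Y(A,M)$, which is more than half of $X$.

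So, except with probability $O(n^{-6}\log n)$, the vertex $u$ draws at most $1+\log_2n$ nonempty batches. Each has $h=O(\kappa\log n)$ right draws. A union bound over $u$ completes the proof. $\square$

**Proof of Proposition 7.1.** In both parts we choose a random instance and fix the algorithm's random bits.

(a) Split $V$ into blocks $V_1,\dots,V_{n/r}$ of size $r$. Join every pair of vertices in the same block or in consecutive blocks. This gives at most $3nr/2$ edges. Each of the $(r!)^{n/r}$ orders that list the blocks in sequence has width $1$. These orders reach distinct leaves of a binary decision tree. The average depth is therefore at least $(n/r)\log_2r!=\Omega(n\log r)$.

(b) Split $V$ into layers $V_1,\dots,V_{n/\kappa}$ of size $\kappa$. Join consecutive layers completely and direct all edges upward. For each odd $i$, independently reverse one uniformly random arc $a\to b$ between $V_i$ and $V_{i+1}$. The result is acyclic, as the order $V_i\setminus\{a\},\,b,\,a,\,V_{i+1}\setminus\{b\}$ shows.

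The set $V_i\cup V_{i+1}$ is covered by one path $a'\to b\to a\to b'$ and $\kappa-2$ single arcs. All of these start in $V_i$ and end in $V_{i+1}$, so they can be concatenated across pairs of layers. Hence the width is at most $\kappa$.

In each of the $n/(2\kappa)$ pairs, the algorithm must query the reversed edge or all the other edges. This takes at least $(\kappa^2-1)/2$ queries in expectation. The total is $\Omega(n\kappa)$. $\square$

## Appendix D. Proofs of final results from Section 2

**Proof of Theorem 2.1.** Start with $E'=E$. While $|E'|>32nL$ and fewer than $L$ passes have been run, apply Algorithm 2, keep the arcs it returns, and remove their edges from $E'$. Then query all edges left in $E'$ and orient them correctly.

By Proposition 5.1, all passes succeed with probability at least
$$1-L(1+2n+2L)n^{-5}=1-O(n^{-3}).$$
On this event each pass at least halves $|E'|$. Since $m/2^L\le n$, at most $32nL$ edges are left for the last step. The passes make $O(nL^3\log n)$ queries in total and contribute at most $nL$ wrong arcs. Every step takes polynomial time. $\square$

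**Proof of Theorem 2.2.** Compute an orientation $D$ by Theorem 2.1. Run Algorithm 3 on $D$ with parameters $1,2,4,\dots$ and fresh randomness, until a run does not report failure. By Proposition 6.1, this happens at a parameter less than $2\kappa$, and the output is always correct.

With probability $1-O(n^{-3})$, the bounds of Theorem 2.1 hold and so do those of Proposition 6.1 in all $O(\log n)$ runs. The runs then query at most $nL$ distinct wrong arcs and, summing a geometric series, $O(n\kappa\log^2n)$ right arcs. This proves the high-probability bound.

No edge is paid for twice, so the exceptional event adds at most $n^2\cdot O(n^{-3})$ to the expectation. For $\kappa=1$, a topological sort of the true orientation gives $\prec$. $\square$

## References

- [ABF+94] N. Alon, M. Blum, A. Fiat, S. Kannan, M. Naor, R. Ostrovsky. Matching nuts and bolts. SODA, 1994.
- [BEHW87] A. Blumer, A. Ehrenfeucht, D. Haussler, M. Warmuth. Occam's razor. *Information Processing Letters*, 1987.
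- [BKL+20] S. Bubeck, B. Klartag, Y. T. Lee, Y. Li, M. Sellke. Chasing nested convex bodies nearly optimally. SODA, 2020.
- [BMS15] J. Balogh, R. Morris, W. Samotij. Independent sets in hypergraphs. *Journal of the AMS*, 2015.
- [BR16] I. Banerjee, D. Richards. Sorting under forbidden comparisons. SWAT, 2016.
- [Cla95] K. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *Journal of the ACM*, 1995.
- [DKM+11] C. Daskalakis, R. Karp, E. Mossel, S. Riesenfeld, E. Verbin. Sorting and selection in posets. *SIAM Journal on Computing*, 2011.
- [HKK11] Z. Huang, S. Kannan, S. Khanna. Algorithms for the generalized sorting problem. FOCS, 2011.
- [JWZZ24] S. H.-C. Jiang, W. Wang, Y. Zhang, Y. Zhang. Algorithms for the generalized poset sorting problem. ICALP, 2024.
- [KMS98] J. Komlós, Y. Ma, E. Szemerédi. Matching nuts and bolts in $O(n\log n)$ time. *SIAM Journal on Discrete Mathematics*, 1998.
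- [KN21] W. Kuszmaul, S. Narayanan. Stochastic and worst-case generalized sorting revisited. FOCS, 2021.
- [KW82] D. Kleitman, K. Winston. On the number of graphs without 4-cycles. *Discrete Mathematics*, 1982.
- [LGD+26] T. Loginov, A. Gasnikov, Y. Dorn, A. Shestakov, N. Tupitsa, O. Osmanov, D. Dvinskikh. The complexity of convex optimization with mismatched geometry. arXiv:2609.32910, 2026.
- [LRSZ21] P. Lu, X. Ren, E. Sun, Y. Zhang. Generalized sorting with predictions. SOSA, 2021.
- [MG26] D. Martínez-Rubio, C. Guzmán. Stable movement for nondual Lipschitz convex optimization: efficiency and nearly optimal oracle rates. arXiv:2609.20701, 2026.
- [ST15] D. Saxton, A. Thomason. Hypergraph containers. *Inventiones Mathematicae*, 2015.
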